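\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fh{\mathfrak{h}}
\newcommand\sw{\mathsf{w}}

\title[2D Bose gas ground state energy to all orders]{Ground state energy of a dilute two-dimensional Bose gas to all orders}
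\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ground state energy density of the dilute two-dimensional Bose gas has an asymptotic expansion to all orders in an inverse logarithm of the gas parameter. The coefficients do not depend on the repulsive interaction, which may be a hard core. We compute the first coefficient beyond Bogoliubov theory.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a dilute Bose gas is how accurately its ground state energy density $e(\rho)$ is determined by the density $\rho$ and the scattering length $a$ alone.

In three dimensions the first two terms are given by the Lee--Huang--Yang formula \cite{LHY}. The upper bound is due to Yau and Yin \cite{YY} and the lower bound to Fournais and Solovej \cite{FS}. The upper bound for hard spheres was obtained recently in \cite{BBCOS}.

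In two dimensions the small parameter is $b=|\ln(\rho a^2)|^{-1}$. The leading term $4\pi\rho^2b$ was predicted by Schick \cite{Schick} and proved by Lieb and Yngvason \cite{LY}. Fournais, Napi\'orkowski, Reuvers and Solovej \cite{FNRS} minimized the Bogoliubov functional, that is, the energy of quasi-free states, for weak potentials with $\int v=\nu b$. They found an expansion up to $o(\rho^2b^2)$ whose last coefficient depends on $\nu$. In the limit $\nu\to8\pi$ it reads
\begin{equation}\label{eq:Bog}
4\pi\rho^2b\left(1+b\ln b+\left(2\Gamma+\tfrac12+\ln\pi\right)b\right),
\end{equation}
where $\Gamma$ is the Euler--Mascheroni constant. Fournais, Girardot, Junge, Morin and Olivieri \cite{FGJMO} then proved that \eqref{eq:Bog} is the true many-body energy for general repulsive potentials, with an error $O(\rho^2b^{2+\eta})$ for some $\eta>0$. To our knowledge this is the most precise result available. An upper bound at positive temperature is given in \cite{HJ}.

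Formula \eqref{eq:Bog} exhausts what Bogoliubov's quadratic theory predicts. The next correction, of order $\rho^2b^3$ up to logarithms, was calculated by Mora and Castin \cite{MC} using formal perturbation theory. Rigorous expansions to all orders are known for mean-field systems in a fixed volume, where there is a spectral gap \cite{Pizzo,BPS}.

In this paper we prove an expansion of $e(\rho)$ to all orders in the thermodynamic limit, and we determine the term of the order considered by Mora and Castin. The theorem is stated in Section \ref{sec:model}. Section \ref{sec:known} lists the known results that we use. Section \ref{sec:simplified} contains an outline of the proof and the main estimates, and the proof is completed in Section \ref{sec:proof}.

\section{The model and main result}\label{sec:model}

Let $v:\R^2\to[0,\infty]$ be measurable and radial. If $v$ is supported in $B(0,R_0)$, its scattering length $a$ is defined by
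\begin{equation}\label{eq:scat}
\inf\Big\{\int_{B(0,r)}2|\nabla f|^2+v|f|^2:\ f=1\text{ on }\partial B(0,r)\Big\}=\frac{4\pi}{\ln(r/a)},\qquad r>R_0 .
\end{equation}
Otherwise $a$ is the limit of the scattering lengths of $v1_{B(0,R_0)}$. We assume $0<a<\infty$. In units $\hbar=2m=1$ the Hamiltonian is the quadratic form
\[
H_N=\sum_{j=1}^N-\Delta_j+\sum_{i<j}v(x_i-x_j)
\]
on symmetric functions. Let $D(N,\ell)$ be its ground state energy in a square of side $\ell$ with Dirichlet conditions, and let
\[
e(\rho)=\lim_{\ell\to\infty,\ N/\ell^2\to\rho}\ell^{-2}D(N,\ell).
\]
For small $\rho a^2$ we define $\delta\in(0,1)$ as the solution of
\begin{equation}\label{eq:delta}
\frac1\delta=-\ln\left(\pi e^{2\Gamma+1}\rho a^2\,\delta\right).
\end{equation}
Thus $\delta/b\to1$ in the dilute limit.

To describe the third coefficient, let $p_1+p_2+p_3=0$, $S_i=|p_i|/\sqrt{p_i^2+2}$, and
\begin{equation}\label{eq:B}
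\Omega=\sum_{i=1}^3\frac{p_i^2}{S_i},\qquad B=\sum_{i<j}p_i\cdot p_j\,(S_i^{-1}-1)(S_j^{-1}-1).
\end{equation}
We define the positive, finite number
\begin{equation}\label{eq:iota}
\iota=\frac1{\pi^2}\iint_{\R^2\times\R^2}\left[\big(1-p_1^2(1-S_1)\big)(1-S_2)(1-S_3)+\frac{B^2S_1S_2S_3}{3\Omega}\right]dp_1dp_2 .
\end{equation}

\begin{theorem}\label{thm:main}
There are real numbers $e_1,e_2,\dots$, independent of $v$, with the following property. For every $M\geq1$ there are constants $A_M,C_M$ such that
\begin{equation}\label{eq:main}
\Big|e(\rho)-4\pi\rho^2\sum_{j=1}^Me_j\delta^j\Big|\leq C_M\rho^2\delta^{M+1}
\end{equation}
whenever $\delta\leq1/C_M$ and $v$ is supported in $B(0,R_0)$ with $\rho R_0^2\leq\delta^{A_M}$. The support condition may be replaced by
\begin{equation}\label{eq:tail}
v(x)\leq C_0|x|^{-2}(a/|x|)^{\eta_0}\quad\text{for }|x|\geq C_0a,
\end{equation}
with $C_0,\eta_0>0$, in which case $C_M$ depends also on $C_0$ and $\eta_0$. The first coefficients are
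\[
e_1=1,\qquad e_2=-\tfrac12,\qquad e_3=-\iota .
\]
\end{theorem}

\begin{remark}
Condition \eqref{eq:tail} is the hypothesis of the main theorem of \cite{FGJMO}. It covers hard discs and every other fixed potential of finite range. With $\ell_b=\ln(\pi e^{2\Gamma+1}b)$, the case $M=3$ gives
\[
e(\rho)=4\pi\rho^2b\left(1+\left(\ell_b-\tfrac12\right)b+\left(\ell_b^2-\iota\right)b^2+O(b^3|\ln b|^3)\right).
\]
The first two terms in the bracket reproduce \eqref{eq:Bog}.
\end{remark}

\begin{remark}
Each $e_j$ is the limit of explicit momentum sums generated by the recursion of Section \ref{sec:construction}. We make no claim about convergence of the series. The numerical prediction of \cite{MC} corresponds to $\iota\approx2.55$. Their integral has a different form, and we do not carry out an analytic comparison with \eqref{eq:iota}.
\end{remark}

\section{Known results}\label{sec:known}

\subsection{General properties of the energy.}
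The limit $e(\rho)$ exists and is convex and non-decreasing \cite{Ruelle}. If $v$ has range at most $1$, repeating a Dirichlet ground state periodically gives
\begin{equation}\label{eq:glue}
e\big(k/(\ell+1)^2\big)\leq D(k,\ell)/(\ell+1)^2 .
\end{equation}
In a finite volume there is a non-negative ground state, and the bosonic ground state energy is also the infimum over all wave functions \cite{LSSY}. Trial states therefore need not be symmetric.

\subsection{Known results in the dilute limit.}
We use only the leading order lower bound
\begin{equation}\label{eq:LY}
e(\rho)\geq4\pi\rho^2b\,(1-o(1))\qquad\text{as }\rho a^2\to0,
\end{equation}
which holds uniformly for potentials supported in $B(0,\rho^{-1/2})$; see \cite{LY} and \cite[Theorem 2.3]{FGJMO}. By \cite[Section 3.2]{FGJMO}, the scattering length $a_0$ of $v1_{B(0,R_0)}$, $R_0>a$, satisfies
\begin{equation}\label{eq:cut}
0\leq\frac{4\pi}{\ln(R_0/a)}-\frac{4\pi}{\ln(R_0/a_0)}\leq\int_{|x|>R_0}v(x)\frac{\ln^2(|x|/a)}{\ln^2(R_0/a)}\,dx .
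\end{equation}

\subsection{Band-limited functions.}
Let $\T=\R^2/L\mathbb Z^2$ with $L\geq2$, and $\widehat F(p)=\int e^{-ipx}F(x)dx$. If $F$ has spectrum in $|p|\leq\nu$, where $\nu\geq1$, then convolution with a reproducing kernel gives
\begin{equation}\label{eq:Bern}
\|F\|_\infty\leq C\nu^2\|F\|_1,\quad\|\nabla F\|_1\leq C\nu\|F\|_1,\quad\int|F|\,d\varpi\leq C\nu^2\|F\|_1\sup_z\varpi(B(z,1/\nu))
\end{equation}
for every positive measure $\varpi$. We also use the standard multiplier estimate: a symbol supported in an annulus $|p|\asymp\nu$, whose derivatives of order $k$ are bounded by $C_k\nu^{-k}$, has a periodic kernel with $L^1$ norm at most $C$. Dyadic pieces always refer to a smooth partition into such annuli. We write $P_\lambda$ for a smooth radial low-pass filter whose symbol is $1$ for $|p|\leq\lambda$ and $0$ for $|p|\geq2\lambda$.

\section{The simplified Hamiltonian}\label{sec:simplified}

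\subsection{Outline of proof.}
We measure lengths in units of the healing length, so that the density $n$ is of order $1/\delta$. At the price of errors that are arbitrarily high powers of $\delta$, we pass to a torus of polynomial size and to a weak, smooth potential of polynomially small range. For the resulting Hamiltonian $H=-\Delta+\mathcal V$ and a real function $U$, the local energy $E_U=\Delta U-|\nabla U|^2+\mathcal V$ satisfies
\begin{equation}\label{eq:gsr}
\langle\Phi e^{-U},H\Phi e^{-U}\rangle=\int\left(E_U\Phi^2+|\nabla\Phi|^2\right)e^{-2U}.
\end{equation}
We construct $U$ as a polynomial in the density fluctuation, such that $E_U$ is almost constant on the set $\cX$ of configurations with small density fluctuations. The lower bound follows once the true ground state is shown to be concentrated on $\cX$. The upper bound follows once $e^{-U}$ can be cut off to $\cX$ at negligible cost. Bose--Einstein condensation is never used.

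The formal expansion of the logarithm of the ground state goes back to Bogoliubov and Zubarev \cite{BZ} and is developed in \cite{Feenberg}. Its algebra is that of multiple Poisson integrals \cite{LP}. The replacement of $v$ by a soft potential originates with Dyson \cite{Dyson}, and other versions of it are used in \cite{LY,FGJMO}. We also use the Hoffmann-Ostenhof differential inequality \cite{HO} and Herbst's argument \cite{Ledoux}.

\subsection{Derivation of the simplified Hamiltonian.}
Let $E_v(N)$ be the ground state energy on $\T$ with the periodized potential $v$. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}[Finite volume]\label{lem:volume}
Let $v$ have range at most $1$.
\begin{enumerate}
\item For all $N$, $D(N,L+\sqrt L)\leq E_v(N)+CN/L$.
\item Suppose that $n=N/L^2\leq L$ and that $e(\rho')=(1+o(1))\rho'^2/(2n)$ as $n\to\infty$, uniformly for $n/2\leq\rho'\leq3n$. Then $|L^{-2}E_v(N)-e(n)|\leq CnL^{-1/4}$ for large $n$.
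\end{enumerate}
\end{lemma}

\begin{lemma}[Change of potential]\label{lem:change}
Let $v_1,v_2$ be supported in $B(0,R)$ and have the same scattering length. If $N\geq L^2$, $E_{v_2}(N)\leq N^2$ and $N^{14}R^{1/12}$ is sufficiently small, then
\[
E_{v_1}(N)\leq E_{v_2}(N)+CN^{14}R^{1/12}.
\]
\end{lemma}

Fix a radial $w_1\in C_c^\infty(B(0,1))$ with $w_1\geq0$, $\widehat w_1\geq0$ and $\int w_1=1$. Put $w=R^{-2}w_1(\cdot/R)$. The simplified Hamiltonian on $\T^N$ is
\begin{equation}\label{eq:H}
H=\sum_{j=1}^N-\Delta_j+h\sum_{i<j}w(x_i-x_j),\qquad n=\frac N{L^2},\qquad h=\frac1n ,
\end{equation}
and $E$ is its ground state energy. In the rest of this section $n$ is large and, for a fixed $A$,
\begin{equation}\label{eq:range}
n\leq L\leq n^A,\qquad n^{-A}\leq R\leq n^{-1}.
\end{equation}
Constants may depend on $A$ and on the order of the expansion. We write $F\lesssim G$ if $F\leq C(\ln(L/R))^CG$.

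To a configuration $X=(x_1,\dots,x_N)$ we associate the measures
\[
\mu=h\sum_j\delta_{x_j},\qquad\sigma=\mu-dx .
\]
Let $\Lambda$ be the largest power of $2$ not exceeding $n^{1/300}$, let $\epsilon=1/\Lambda$, and define
\[
\cX=\{X:\ \|P_\lambda\sigma\|_\infty\leq\epsilon\lambda\ \text{ for }\lambda=1,2,4,\dots,\Lambda\}.
\]

\subsection{A priori estimates.}
We first show that a local density fluctuation costs energy, with an error that does not grow with the volume. Put $\|f\|_*=\int_\T\sup_{B(x,1)}(|f|+|\nabla f|)\,dx$.

\begin{lemma}[Local stability]\label{lem:stab}
If $f$ is real and $\|f\|_*\leq1$, then
\[
H-E\geq\pm\int f\,d\sigma-Cn^{-1/72}.
\]
\end{lemma}

\begin{proof}
Let $\Psi>0$ be the normalized ground state of $H_f=H+\int f\,d\mu$, and let $\E$ denote expectation with respect to $\Psi^2$. Put
\[
r=n^{-1/4},\qquad\tau=n^{-1/9},\qquad s=n^{1/72},\qquad m=\chi*\mu,
\]
where $\chi\leq Cr^{-2}$ is a radial probability density supported in $B(0,r)$. We shall prove that the one-particle density is bounded by $Cn$ and that
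\begin{equation}\label{eq:goal}
\E\int_{B(y,2)}(m-1)^2\leq Cs^{-2}\qquad\text{for all }y\in\T .
\end{equation}
These two facts give $|\E\int f\,d\sigma|\leq C/s+Cr$. Hence $H_f\geq\langle\Psi,H_f\Psi\rangle\geq E+\int f-C/s$, and the lemma follows by applying this to $\pm f$.

Let $\mu'=h\sum_{j\geq2}\delta_{x_j}$, $V=w*\mu'$ and $\fh=-\Delta_1+V(x_1)$. Let $\cE_k$ be the ground state energy of $H_f$ with $k$ particles and the same $h$. Adding a particle in the constant state shows that $\cE_{k+1}\leq\cE_k+1+h$ for $k<N$. Since $H_f\geq\cE_{N-1}+\fh-h$, every Lipschitz function $g$ satisfies
\begin{equation}\label{eq:remove}
\langle g\Psi,(\fh-1-2h)g\Psi\rangle\leq\langle g\Psi,(H_f-\cE_N)g\Psi\rangle=\E|\nabla g|^2 .
\end{equation}
We also need a one-body estimate. Let $\varrho_1,\varrho_2\leq n^C$ be probability densities on a ball $B$ of radius $3r$, and let $\psi_B$ be the mean of $\psi$ on $B$. The Sobolev inequality $\|\psi-\psi_B\|_{L^k(B)}\leq C\sqrt k\|\nabla\psi\|_{L^2(B)}$, with $k\approx\ln n$, gives $\int\varrho_i|\psi-\psi_B|^2\leq C\ln n\int_B|\nabla\psi|^2$. As $|\psi_B|\leq r^{-1}\|\psi\|_{L^2(B)}$, we obtain
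\begin{equation}\label{eq:sob}
\Big|\int(\varrho_1-\varrho_2)\psi^2\Big|\leq\frac{C\ln n}r\int_B\left(|\nabla\psi|^2+\psi^2\right).
\end{equation}

\emph{Step 1: upper bounds on the density.}
Divide $\T$ into squares $Q$ of side between $r$ and $2r$. Call $Q$ crowded if $\mu'(Q)\geq8|Q|$, and let $1_{\rm cr}$ be the indicator of the crowded squares. In $V$ keep only $\lceil8n|Q|\rceil$ particles from each crowded square and discard all others. For each particle kept, use \eqref{eq:sob} to replace $w(\cdot-x_j)$ by $1_Q/|Q|$. The total error is at most $Cr\ln n\,(1-\Delta_1)$, so $\fh\geq8\cdot1_{\rm cr}(x_1)-\frac12$.

Let $\theta(x)=e^{-{\rm dist}(x,y)}$, $Z=1+\int\theta\,d\mu$ and $g^2=\theta(x_1)Z^k$, with $k$ fixed. Then $|\nabla g|^2\leq(\frac12+\frac12k^2h)g^2\leq g^2$, and \eqref{eq:remove} gives $\E[g^2(8\cdot1_{\rm cr}(x_1)-3)]\leq0$. Symmetrize in the particles. The uncrowded squares contribute at most $C$ to $\int\theta\,d\mu$, so $\E[Z^k(5Z-C)]\leq0$. Hence $\E Z^k\leq C^k$.

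Let $\varrho=\int\Psi^2dx_{k+1}\cdots dx_N$. The eigenvalue equation and the bound $\cE_N-\cE_{N-k}\leq k(1+h)$ give $\Delta\varrho\geq-4k\varrho$. By the mean value inequality and the moment bound just proved, the $k$-particle density of $\Psi$ is at most $C_kn^k$. Markov's inequality and a union bound now show that
\begin{equation}\label{eq:nocrowd}
\sup_z\mu(B(z,6r))\leq r^{3/2}\quad\text{with probability }1-O(n^{-\infty}).
\end{equation}

\emph{Step 2: smoothing the potential.}
Let $T$ be an area-preserving diffeomorphism of $\T$ such that $T$ and $T^{-1}$ are $2$-Lipschitz. Put $V^T=V\circ T$ and $V_r^T=\chi*((\chi*\mu')\circ T)$, omitting the superscript if $T$ is the identity. The contribution of $x_j$ to either function is $h$ times a probability density on $B(T^{-1}x_j,3r)$. Sum \eqref{eq:sob} over $j$ when $\mu'$ satisfies the bound in \eqref{eq:nocrowd}, and use that both potentials are at most $n^C$ otherwise. Since $r^{1/2}\ln n=o(\tau)$, for $g=g(x_1)$ with $|g|\leq1$ we get
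\begin{equation}\label{eq:smooth}
|\langle g\Psi,(V^T-V^T_r)g\Psi\rangle|\leq\tau\langle g\Psi,(1-\Delta_1)g\Psi\rangle+O(n^{-\infty}).
\end{equation}
By symmetry, and because $hN=L^2$,
\begin{equation}\label{eq:sym}
L^2\langle g\Psi,V_r^Tg\Psi\rangle=\E\int\big(\chi*(g^2\mu)\big)\,(m\circ T)+O(hr^{-2})\,\E\int g^2d\mu .
\end{equation}

\emph{Step 3: removing and inserting a particle.}
Let $\ell=s^3$, so that $\tau\ell^2=s^{-2}$. From now on let $\theta(x)=e^{-{\rm dist}(x,y)/\ell}$, and put $\mathcal T=L^2\int\theta(x_1)|\nabla_1\Psi|^2$. By Step 1, the expectations of $\int\theta\,d\mu$ and $\int\theta m^2$ are at most $C\ell^2$. Take $g=\sqrt{\theta(x_1)}$ in \eqref{eq:remove} and multiply by $L^2$. The right side is at most $C$, and $L^2\|\nabla_1(g\Psi)\|^2\geq\frac12\mathcal T-C$. As $\theta$ changes by a factor $1+O(r)$ over distances $r$, \eqref{eq:smooth} and \eqref{eq:sym} yield
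\begin{equation}\label{eq:death}
\tfrac13\mathcal T+\E\int\theta\,(m^2-m)\leq C .
\end{equation}
Next trace out the first particle and replace it by one in the state $\psi=(\theta/\int\theta)^{1/2}$. The energy cannot decrease, so
\[
\langle\Psi,\fh\Psi\rangle\leq\|\nabla\psi\|^2+\E\int\psi^2V+2h .
\]
The left side is at least $1-C\tau$, by \eqref{eq:smooth} and \eqref{eq:sym} with $g=1$ and by $\int m^2\geq L^2$. Multiplying by $\int\theta\leq C\ell^2$ gives $\E\int\theta(1-m)\leq C$. Adding \eqref{eq:death}, we find
\begin{equation}\label{eq:localenergy}
\mathcal T+\E\int\theta\,(m-1)^2\leq C .
\end{equation}

\emph{Step 4: moving a particle.}
For $|z|\leq s$ there is an area-preserving $T$ that is the identity outside $B(y,\ell)$, equals $x\mapsto x+z$ on $B(y,2)$, and satisfies $\|DT-1\|_\infty\leq Cs/\ell$. Indeed, take the time-one Hamiltonian flow of a linear function cut off at scale $\ell$. Comparing $\Psi$ with $\Psi(T^{-1}x_1,x_2,\dots,x_N)$ gives
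\[
L^2\,\E\big[V(x_1)-V^T(x_1)\big]\leq C\frac s\ell\,\mathcal T+Ch\ell^2 .
\]
Both $V-V^T$ and $V_r-V_r^T$ vanish outside $B(y,\ell+1)$. We may therefore apply \eqref{eq:smooth} and \eqref{eq:sym} with a cut-off $g$ that equals $1$ on this ball and vanishes outside $B(y,2\ell)$. Using \eqref{eq:localenergy} we get
\[
\frac12\E\int(m-m\circ T)^2=\E\int m\,(m-m\circ T)\leq C\frac s\ell+C\tau\ell^2\leq Cs^{-2}.
\]
Thus $\E\int_{B(y,2)}(m(x)-m(x+z))^2dx\leq Cs^{-2}$. By \eqref{eq:localenergy}, the average over $|z|\leq s$ of $\E\int_{B(y,2)}(m(x+z)-1)^2dx$ is also at most $Cs^{-2}$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proposition}[A priori estimate]\label{prop:apriori}
The normalized ground state $\Psi_0$ of $H$ satisfies $\int_{\cX^c}\Psi_0^2=O(n^{-\infty})$.
\end{proposition}

\begin{proof}
Suppose $\|f\|_*\leq1$ and $\||\nabla f|^2\|_*\leq1$, and put $\phi=\int f\,d\sigma$. Let $\E_\alpha$ be the expectation in the normalized state proportional to $e^{\alpha\phi}\Psi_0$, for $0\leq\alpha\leq n^{1/4}$. The energy of this state exceeds $E$ by
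\[
\eta=\alpha^2h\,\E_\alpha\int|\nabla f|^2d\mu\leq\alpha^2h(\eta+2),
\]
where we applied Lemma \ref{lem:stab} to $|\nabla f|^2$. Hence $\eta\leq Cn^{-1/2}$. A second application gives
\[
\frac d{d\alpha}\ln\E_0e^{2\alpha\phi}=2\E_\alpha\phi\leq Cn^{-1/72}.
\]
Integrating, and doing the same for $-f$, we find $|\phi|\leq Cn^{-1/72}$ with probability $1-O(n^{-\infty})$.

The kernel of $P_\lambda$, centred at any $y$ and divided by $C\lambda^4$, is an admissible $f$. For $\lambda\leq\Lambda$ we have $C\lambda^4n^{-1/72}\leq\epsilon\lambda/2$. Since $P_\lambda\sigma$ has Lipschitz constant at most $n^C$, a union bound over $n^C$ points $y$ finishes the proof.
\end{proof}

\subsection{Approximate solution of the eigenvalue equation.}\label{sec:construction}
Let $\widetilde w=P_{R^{-2}}w$ and denote its symbol by $\sw(p)\geq0$. Then $\|w-\widetilde w\|_\infty=O(R^\infty)$. Define $\omega$ and the periodic function $u_2$ by
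\begin{equation}\label{eq:u2}
\omega(p)=\sqrt{p^4+2p^2\sw(p)},\qquad\widehat u_2(p)=\frac12\Big(\frac{\omega(p)}{p^2}-1\Big)=\frac{\sw(p)}{\omega(p)+p^2}\quad(p\neq0),
\end{equation}
and $\widehat u_2(0)=0$. Uniformly in $R$, we have $\omega\asymp|p|+p^2$ and $|\nabla^k\omega|\leq C_k|p|^{-k}\omega$. So the dyadic pieces of $u_2$, and of the kernel of $e^{-t\omega}$, at frequency $\nu$ have $L^1$ norms at most
\begin{equation}\label{eq:dyadic}
C(\nu+\nu^2)^{-1}\qquad\text{and}\qquad Ce^{-ct(\nu+\nu^2)},
\end{equation}
respectively.

For a function $u$ on $\T^k$ define $I(u)=I(u;X)$ as follows. Choose a subset of the variables and sum them over distinct particles of $X$, with a factor $h$ for each. Integrate each remaining variable against $-dx$, and sum over all subsets. Then
\[
\sum_k\frac1{k!}I(f^{\otimes k})=e^{-\int f}\prod_j(1+hf(x_j)).
\]
Taking the logarithm of this generating function, and multiplying two copies of it, gives the first two of the following rules. The last two follow directly from the definition.
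\begin{enumerate}
\item[(a)] $I(u)$ is a sum over partitions of the variables. A singleton is integrated against $\sigma$. The variables in a block of size $i\geq2$ are identified and integrated against $(-h)^{i-1}(i-1)!\,\mu$.
\item[(b)] $I(u)I(u')$ is a sum of terms $I(\cdot)$ over partial matchings of the variables of $u$ with those of $u'$. Each matched pair is identified, gives a factor $h$, and is either kept or integrated against $dx$.
\item[(c)] $I(u;X\cup x)=I(u;X)+h\sum_iI(u|_{x_i=x};X)$.
\item[(d)] $\int I(u|_{x_1=x};X\setminus x)\,\mu(dx)=I(u;X)+I(\int u\,dx_1;X)$.
\end{enumerate}
Let $U=nI(u)$, where $u$ is a finite sum of translation invariant kernels with various numbers of variables. Since $\int d\sigma=0$, rules (b)--(d) give
\begin{equation}\label{eq:HJ}
hE_U=\tfrac12L^2+I\big(\Delta u-\cQ(u,u)+\tfrac12w\big).
\end{equation}
Here $\cQ(u,u')$ is the sum of all terms obtained in the following way. Identify one variable of $u$ with one of $u'$, and form $\nabla u\cdot\nabla u'$ in this variable. Match and identify $l\geq0$ further pairs and multiply by $h^l$. Finally integrate over some $l'$ of the $l+1$ common variables.

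We assign the \emph{degree} $k-2+3j$ to $h^j$ times a kernel with $k$ variables, and solve for $u=\sum_{d\geq0}u^{(d)}$ degree by degree, with $\widetilde w$ in place of $w$. Start with $u^{(0)}=\frac12u_2(x_1-x_2)$. As $p^2\widehat u_2+p^2\widehat u_2^2=\frac12\sw$ for $p\neq0$, the terms of degree zero in \eqref{eq:HJ} cancel up to the constant kernel $\frac12L^{-2}$.

A term of $\cQ(u^{(d)},u^{(d')})$ has degree $d+d'+1+2l-l'$. This exceeds $d+d'$ unless $l=0$ and $l'=1$. In that case, if one factor is $u^{(0)}$, the term acts on the other factor as the multiplier $\sum_ip_i^2\widehat u_2(p_i)$. Hence for $d\geq1$ the part of $\Delta u-\cQ(u,u)$ of degree $d$ is
\[
-\Omega u^{(d)}-q^{(d)},\qquad\Omega=\sum_i\omega(p_i),
\]
where $q^{(d)}$ involves only kernels of lower degree. For each component $h^jq$ of $q^{(d)}$ with $k\geq2$ variables and mean value $\bar q$, we let the corresponding component of $u^{(d)}$ be
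\begin{equation}\label{eq:invert}
-h^j\int_0^\infty e^{-t\Omega}(q-\bar q)\,dt .
\end{equation}
Components with $k=1$ are constant, so $I$ vanishes on them. For $d=3j-2$ the component with $k=0$ is a number, which we write as $-L^2c_jh^j$. The kernels and the numbers $c_j=c_j(R,L)$ do not depend on $N$.

To estimate the kernels we introduce a class of functions that is stable under the recursion. An \emph{edge function of scale} $\lambda\geq1$ is a function $\psi$ on $\T$ with spectrum in $|p|\leq\lambda$ and $\|\psi\|_1\leq\lambda^{-2}$. By \eqref{eq:Bern}, $\|\psi\|_\infty\leq C$. An \emph{atom} is a product
\[
F=\prod_e\psi_e(x_{e_+}-x_{e_-})
\]
of edge functions over the edges of a connected multigraph without loops, whose vertices are the variables. We allow at most $C$ edges, of scales $\lambda_e\leq CR^{-2}$. Let $\lambda_i(F)$ be the largest scale of an edge at the vertex $i$, or $1$ if there is none. A function belongs to $\cK_i^\alpha$ if it is an integral of functions $\lambda_i(F)^\alpha F$ against a measure on atoms of total variation $\lesssim1$. We write $\cK=\cK^0_i$.

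\begin{lemma}\label{lem:kernels}
Strip all components of their powers of $h$. Every component $u$ of $u^{(d)}$ satisfies, for each $i$,
\begin{equation}\label{eq:ubounds}
\nabla_iu\in\cK_i^1,\qquad u(\dots,x_i+z,\dots)-u\in(1+|z|)\cK .
\end{equation}
Every term $q$ of $\cQ(u^{(d)},u^{(d')})$ satisfies $|\int q|\lesssim L^2$ and, if it has any variables, belongs to some $\cK_i^2$. In particular $|c_j|\lesssim1$.
\end{lemma}

\begin{proof}
Translating one variable maps atoms to atoms with the same scales. So convolution in one variable with a function of $L^1$ norm $\lesssim1$ preserves all classes. By \eqref{eq:Bern}, $\nabla_i$ maps $\cK$ into $\cK^1_i$.

Let $F$ be an atom and let $e$ be an edge of largest scale at $i$, with function $\psi_e(x_i-x_{i'})$. Let $F^z$ be the product of the other edge functions, evaluated at $x_i=x_{i'}+z$. It is a bounded multiple of an atom in the remaining variables, since edges that become loops give bounded constants. Denoting convolution in $x_i$ by $*_i$, we have
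\begin{equation}\label{eq:contract}
\int F\,dx_i=\int\psi_e(z)F^z\,dz,\qquad \mathsf k*_iF=\int\psi_e(z)\,\mathsf k(x_i-x_{i'}-z)\,F^z\,dz .
\end{equation}
Since $\|\psi_e\|_1\leq\lambda_i(F)^{-2}$, integration over $x_i$ maps $\cK_i^2$ into $\cK$. It also preserves $\cK^2_{o}$ for $o\neq i$. Indeed, an edge at $o$ either survives in $F^z$ with the same scale, or becomes a loop. In the latter case it was an edge at $i$, so its scale is at most $\lambda_e$.

Assume \eqref{eq:ubounds} for two kernels. The product of two atoms with common variables is an atom, and the largest scale at a common variable is the larger of the two. So the product in the definition of $\cQ$ lies in $\cK^2_o$, where $o$ is the differentiated variable. Integrate first over the variables other than $o$, and then over $x_o$ if required. This proves the assertions on $q$; the integration over the very last variable gives the factor $L^2$.

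For $u^{(0)}$, \eqref{eq:ubounds} follows from \eqref{eq:dyadic}. It remains to prove it for \eqref{eq:invert} with $q\in\cK_o^2$. The spectrum of $q$ is bounded by $CR^{-2}$. We may thus replace the kernel of $e^{-t\omega}$ by a smooth truncation $\mathsf k_t$ at this frequency. By \eqref{eq:dyadic},
\[
\|\mathsf k_t\|_1\lesssim1,\qquad\int_{1/2}^\infty\|\nabla \mathsf k_t\|_1\,dt\lesssim1 .
\]
Moreover $\mathsf k_t$ is a linear combination of edge functions whose coefficients have total size
\[
M_t\lesssim\sum_\lambda\lambda^2e^{-ct(\lambda^2-1)},
\]
where the sum is over dyadic $1\leq\lambda\leq CR^{-2}$. The second identity in \eqref{eq:contract}, applied at $o$, gives $e^{-t\Omega}q\in M_t\cK$. As $M_{1/2}\lesssim1$ and $\int_0^1M_t\,dt\lesssim1$, both $e^{-\Omega/2}q$ and $\int_0^1e^{-t\Omega}q\,dt$ belong to $\cK$. This proves \eqref{eq:ubounds} for the part $t\leq1$ of \eqref{eq:invert}.

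For $t\geq1$ write $e^{-t\Omega}=e^{-(t-1/2)\Omega}e^{-\Omega/2}$ and let $\nabla_i$ act on $\mathsf k_{t-1/2}$. The gradient of this part is then in $\cK$, and the bound on differences follows by integration along a segment.
\end{proof}

We next evaluate atoms on good configurations. Suppose that $X\in\cX$, or that $X$ is obtained from a configuration in $\cX$ by removing one particle. Put $\bar\nu=\min(\max(\nu,1),\Lambda)$. Since $\|P_\Lambda\mu\|_\infty\leq C$, testing with a non-negative band-limited bump gives $\mu(B(z,1/\Lambda))\leq C\Lambda^{-2}$. Consequently, for functions $F$ with spectrum in $|p|\leq\nu$, $\nu\geq1$:
\begin{gather}
\int|F|\,d\mu\leq C(\nu/\bar\nu)^2\|F\|_1,\label{eq:mass}\\
\int F\,d\sigma=\int F\,d\sigma_\nu\quad\text{for a measure $\sigma_\nu$ with }|\sigma_\nu|\leq C\epsilon\bar\nu\,(\mu+dx).\label{eq:replace}
\end{gather}
In \eqref{eq:replace} take $\sigma_\nu=P_\lambda\sigma$ with dyadic $\lambda\in[\nu,2\nu)$ if $\nu\leq\Lambda$, and $\sigma_\nu=\sigma$ otherwise.

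\begin{lemma}\label{lem:eval}
For such $X$ and an atom $F$ with $k$ variables,
\[
|I(F|_{x_i=x})|\leq C\epsilon^{k-1},\qquad|I(F)|\leq CL^2\epsilon^{k-1}.
\]
\end{lemma}

\begin{proof}
Use rule (a). Identifying variables gives a bounded multiple of an atom. A block of size $i'\geq2$ carries a factor $h^{i'-1}\leq\epsilon^{i'}$. In a singleton variable $o$ the spectrum is at most $C\lambda_o$, so we can use \eqref{eq:replace}. After extracting $\epsilon^{k-1}$, it remains to integrate the absolute value of an atom against $\bar\lambda_o(\mu+dx)$ in every variable $o$ except the fixed one.

Choose a spanning tree with maximal total scale and bound the other edge functions by $C$. Integrating from the leaves, each tree edge gives $C\bar\lambda_e^{-2}$ by \eqref{eq:mass}. In a maximal tree the largest scale at every vertex is attained on a tree edge. Hence $\prod_o\bar\lambda_o\leq\prod_{e\in{\rm tree}}\bar\lambda_e^2$, which proves the first bound. For the second, fix the block containing $x_1$ and integrate over it last.
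\end{proof}

From now on $U=nI(u^{(0)}+\dots+u^{(K)})$. Let $\varphi=u_2*\sigma$ and $\partial_zF=F(\cdot+z)-F$. Let $X^{j,z}$ be the configuration $X$ with $x_j$ replaced by $x_j+z$.

\begin{corollary}\label{cor:U}
Given $M$, if $K$ is sufficiently large depending on $M$ and $A$, then for $X\in\cX$
\begin{gather}
\Big|\frac{hE_U}{L^2}-\frac12-\sum_{j=1}^Mc_jh^j\Big|\lesssim h^{M+1}+L^{-2},\label{eq:flat}\\
|U(X^{j,z})-U(X)-\partial_z\varphi(x_j)|\lesssim\epsilon^2(1+|z|).\label{eq:incr}
\end{gather}
Moreover $|E_U|\leq n^C$ on all of $\T^N$.
\end{corollary}

\begin{proof}
Take $K\geq3M$. Besides $L^2(\frac12+\sum_{j\leq M}c_jh^j)$, the following terms remain in \eqref{eq:HJ}.
\begin{itemize}
\item Terms without variables and with $j>M$. They are $\lesssim L^2h^{M+1}$.
\item The constant kernels $\bar q$ with $k\geq2$ variables. We have $|\bar q|\lesssim L^{2-2k}$. By (a) and $\int d\sigma=0$, $I(1^{\otimes k})$ is a polynomial in $h$ with coefficients $O(L^k)$. So these terms are $\lesssim1$.
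\item Terms with variables and of degree greater than $K$. By Lemmas \ref{lem:kernels} and \ref{lem:eval} and $h\leq\epsilon^3$, they are $\lesssim L^2R^{-4}\epsilon^{K+1}$. This is negligible for large $K$.
\item The term $\frac12I(w-\widetilde w)=O(n^{-\infty})$.
\end{itemize}
This proves \eqref{eq:flat}. For \eqref{eq:incr} use (c), \eqref{eq:ubounds} and Lemma \ref{lem:eval}. A component $h^{j'}u$ with $k$ variables contributes $\lesssim h^{j'}\epsilon^{k-1}(1+|z|)$, and $u^{(0)}$ contributes $\partial_z\varphi(x_j)-h\,\partial_zu_2(0)$. The last assertion follows from \eqref{eq:HJ} and Lemma \ref{lem:kernels}.
\end{proof}

\subsection{Localization of the trial state.}
We have no control of $U$ outside $\cX$. We cut it off using a Lyapunov function for a jump process that is reversible with respect to $e^{-2U}$.

\begin{proposition}\label{prop:trial}
For every $J$ and all large $n$ there is a non-zero Lipschitz function $\Phi$ supported in $\cX$ with $\int|\nabla\Phi|^2e^{-2U}\leq n^{-J}\int\Phi^2e^{-2U}$.
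\end{proposition}

\begin{proof}
Let $\gamma$ be the Gaussian density on $\R^2$ with $\widehat\gamma(p)=e^{-p^2}$, and put
\[
\cG F(X)=\sum_j\int\gamma(z)\Big(1-\tanh\big(U(X^{j,z})-U(X)\big)\Big)\big(F(X^{j,z})-F(X)\big)\,dz .
\]
This generator is symmetric with respect to $e^{-2U}dX$. It stays symmetric on any subset if the jumps leaving that subset are suppressed.

Let $\cA(p)=(1-e^{-p^2})(1+2\widehat u_2(p))$. Then $\cA\asymp\min(|p|,1)$ and $|\nabla^k\cA|\leq C_k|p|^{-k}\cA$. For dyadic $1\leq\lambda\leq\Lambda$, $t\geq0$ and $y\in\T$, let $f$ be the kernel of $\lambda^{-1}P_\lambda e^{-t\cA}$, centred at $y$ and with its mean removed. Put $\phi=\phi_{\lambda,t,y}=\int f\,d\sigma$. The multiplier estimate gives
\begin{equation}\label{eq:f}
\|f\|_1\lesssim\lambda^{-1}e^{-ct/L},\qquad\|f\|_\infty\lesssim\lambda e^{-ct/L},\qquad\|\partial_zf\|_1\lesssim\frac{1+|z|}{\lambda(1+t)}.
\end{equation}

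Let $X\in\cX$. By \eqref{eq:dyadic}, \eqref{eq:mass} and \eqref{eq:replace}, the dyadic pieces of $\varphi$ satisfy $\|\partial_z\varphi_\nu\|_\infty\leq C(1+|z|)\epsilon/\bar\nu$. Together with \eqref{eq:incr}, this shows that the jump rate equals $\gamma(z)(1-\partial_z\varphi(x_j))$ up to an error $\lesssim\gamma(z)\epsilon^2(1+|z|)^2$. By \eqref{eq:mass} and \eqref{eq:f}, up to an error $\lesssim\epsilon^2/(1+t)$, $\cG\phi$ therefore equals
\[
\int\gamma(z)\int(1-\partial_z\varphi)\,\partial_zf\,d\mu\,dz=-\int\cA f\,d\sigma-\int\gamma(z)\int\partial_z\varphi\,\partial_zf\,d\sigma\,dz .
\]
The first term on the right is $\partial\phi/\partial t$. In the second, $\partial_z\varphi_\nu\,\partial_zf$ has spectrum bounded by $C\max(\nu,\lambda)$. So \eqref{eq:replace} and \eqref{eq:mass} bound its integral against $\sigma$ by
\[
C\epsilon\max(\bar\nu,\lambda)\,(1+|z|)\frac\epsilon{\bar\nu}\,\|\partial_zf\|_1\lesssim\frac{\epsilon^2(1+|z|)^2}{1+t}.
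\]
Thus, with $\beta=\epsilon^{7/4}$, we have $|\cG\phi-\partial\phi/\partial t|\leq\beta/(1+t)$ for large $n$. The jumps of $\phi$ are $\lesssim h\lambda$, and the sum of their squares weighted by the rates is $\lesssim h/(1+t)$. These quantities are at most $\beta$ and $\beta^2/(1+t)$. For an even integer $\kappa$, Taylor's formula and Young's inequality now give
\begin{equation}\label{eq:Gphi}
\cG(\phi^\kappa)\leq\frac{\partial\phi^\kappa}{\partial t}+\frac1{1+t}\Big(\frac12\phi^\kappa+C_\kappa\beta^\kappa\Big)\qquad\text{on }\cX .
\end{equation}
Define
\[
G=\sum_\lambda\int_0^{L^2}(1+t)\int_\T\phi_{\lambda,t,y}^\kappa\,dy\,dt,\qquad\cY=\{G^{1/\kappa}\leq\epsilon^{3/2}\}.
\]
In what follows, the exponent in $n^C$ does not depend on $\kappa$. By \eqref{eq:f}, $|\phi|\leq\beta$ at $t=L^2$. So \eqref{eq:Gphi} and integration by parts in $t$ yield
\begin{equation}\label{eq:Lyap}
\cG G\leq-\frac G{2(1+L^2)}+C_\kappa n^C\beta^\kappa\qquad\text{on }\cX .
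\end{equation}

The functions $\phi_{\lambda,t,y}$ are Lipschitz in $(t,y,X)$ with constant $n^C$, and $\phi_{\lambda,0,y}=\lambda^{-1}P_\lambda\sigma(y)$. Hence $G\geq n^{-C}(\epsilon/2)^\kappa$ outside $\cX$, so that $\cY\subset\cX$ for large $\kappa$. For independent uniformly distributed particles, Rosenthal's inequality bounds the mean of $G$ by $C_\kappa n^C\beta^\kappa$. So $\cY$ has positive measure for large $\kappa$.

Let $\mathbb P$ be the probability measure proportional to $1_\cY e^{-2U}dX$. A jump leaving $\cY$ increases $G$, so \eqref{eq:Lyap} remains true when these jumps are suppressed. The left side then has $\mathbb P$-mean zero. Consequently $\int G\,d\mathbb P\leq C_\kappa n^C\beta^\kappa$, and
\[
\mathbb P\big(G^{1/\kappa}>\tfrac12\epsilon^{3/2}\big)\leq C_\kappa n^C\epsilon^{\kappa/4}.
\]
Take $\Phi=\zeta(\epsilon^{-3/2}G^{1/\kappa})$, where $\zeta$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. As $G^{1/\kappa}$ is a weighted $L^\kappa$ norm of the functions $\phi$, we have $|\nabla\Phi|\leq n^C$. Choosing $\kappa$ large completes the proof.
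\end{proof}

\section{Ground state energy expansion - proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Analysis of $H$.}
Taking $\Phi=\Psi_0e^U$ in \eqref{eq:gsr} gives $E\geq\int E_U\Psi_0^2$. By Proposition \ref{prop:apriori} and $|E_U|\leq n^C$, the complement of $\cX$ contributes $O(n^{-\infty})$ to this integral. Taking instead the function $\Phi$ of Proposition \ref{prop:trial} gives $E\leq\sup_\cX E_U+n^{-J}$. So \eqref{eq:flat} implies that, under \eqref{eq:range},
\begin{equation}\label{eq:soft}
\Big|\frac{hE}{L^2}-\frac12-\sum_{j=1}^Mc_j(R,L)h^j\Big|\lesssim h^{M+1}+L^{-2},\qquad|c_j(R,L)|\lesssim1 .
\end{equation}

\subsection{Removal of the cut-offs.}\label{sec:removal}
We first relate $h$ to $\delta$. Let $a$ be the scattering length of $hw$, and put
\[
r_0^2=8e^{-2\Gamma-1},\qquad g(x)=-\frac1{4\pi}\ln\frac{|x|}{r_0},\qquad h_0=\frac{4\pi}{\ln(r_0/a)}.
\]
The scattering solution normalized to $1$ at $|x|=r_0$ satisfies
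\begin{equation}\label{eq:Born}
f=1-h\,g*(wf),\qquad h_0=h\int wf .
\end{equation}
Use the same equation with $R$ in place of $r_0$. Scaling and a Neumann series show that $2\ln(R/a)=8\pi/h+\vartheta(h)$, where $\vartheta$ is analytic near $0$ and depends only on $w_1$. At density $n=1/h$, equation \eqref{eq:delta} becomes
\begin{equation}\label{eq:hdelta}
\frac1\delta=\frac{8\pi}{h_0}+\ln\frac h{8\pi\delta},\qquad\frac{8\pi}{h_0}=\frac{8\pi}h+\vartheta(h)+2\ln\frac{r_0}R .
\end{equation}
By the implicit function theorem, $h=8\pi\delta\,\xi(\delta,\delta\ln R)$, where $\xi$ is analytic near the origin and $\xi(0,0)=1$.

Fix $M$ and a small $\delta_*$, and choose
\[
L=\delta_*^{-8M},\qquad R=L^{-600}.
\]
Let $v$ and $\rho$ satisfy $\delta\asymp\delta_*$ and $\rho R_0^2\leq\delta^{10^4M}$. Determine $h$ from \eqref{eq:hdelta} and rescale lengths so that the density is $n=1/h$. Then $v$ and $hw$ have the same scattering length, both are supported in $B(0,R)$, and \eqref{eq:range} holds with $A=5000M$. Assume for the moment that $N=nL^2$ is an integer.

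The constant trial state gives $E_{hw}(N')\leq hN'^2/(2L^2)$. Applying Lemma \ref{lem:change} in both directions, we get $|E_v(N')-E_{hw}(N')|\leq1$ for $N/4\leq N'\leq4N$. Together with Lemma \ref{lem:volume}(1), \eqref{eq:glue} and \eqref{eq:LY}, this verifies the hypothesis of Lemma \ref{lem:volume}(2). The ratio $e(\rho)/\rho^2$ is scale invariant, so \eqref{eq:soft} gives
\begin{equation}\label{eq:poly}
\frac{e(\rho)}{\rho^2}=h\Big(\frac12+\sum_{j=1}^Mc_jh^j\Big)+O(\delta_*^{M+1})=\Pi_{\delta_*}(\delta)+O(\delta_*^{M+1/2}).
\end{equation}
Here $\Pi_{\delta_*}$ is the Taylor polynomial of degree $M$ in $\delta$ of the main term in the middle. It does not depend on $v$. The Taylor remainder is $\lesssim\delta_*^{M+1}$ because $|c_j|\lesssim1$. Consecutive integer values of $nL^2$ correspond to densities $\rho$ whose ratio is $1+O(L^{-2})$. By monotonicity of $e$, \eqref{eq:poly} therefore holds without the integrality assumption.

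Apply \eqref{eq:poly} to hard discs, for which the range condition holds for all small $\delta$. We find that $\Pi_{\delta_*}-\Pi_{\delta_*/2}=O(\delta_*^{M+1/2})$ on $[\delta_*,2\delta_*]$. Norms on polynomials of degree at most $M$ are equivalent, so the coefficient of $\delta^j$ in this difference is $O(\delta_*^{M+1/2-j})$. Summing over dyadic $\delta_*$, we see that the $j$-th coefficient of $\Pi_{\delta_*}$ converges to a limit $4\pi e_j$, with an error of the same order.

Inserting this in \eqref{eq:poly} proves \eqref{eq:main} for general $v$, with error $O(\rho^2\delta^{M+1/2})$. By uniqueness of asymptotic expansions, $e_j$ does not depend on $M$. Replacing $M$ by $M+1$ gives the stated error.

\subsection{The first three coefficients.}
Put $S(p)=p^2/\omega(p)$ and $S(0)=0$. Define $B$ by \eqref{eq:B} with $S_i=S(p_i)$. Let $\mathsf t$ be the periodic function with $\widehat{\mathsf t}=S-1$. We claim that
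\begin{equation}\label{eq:c12}
c_1=-\frac1{L^2}\sum_pp^2\widehat u_2(p)^2,\qquad c_2=\frac18\int_\T \mathsf t^2\Delta \mathsf t-\frac1{24L^4}\sum\frac{B^2S_1S_2S_3}\Omega+O(L^{-1}),
\end{equation}
where the last sum is over non-zero lattice momenta with $p_1+p_2+p_3=0$.

The formula for $c_1$ is read off from the recursion, which also shows that the symmetrized kernel $u^{(1)}$ has symbol $B/(12\Omega)$. To find $c_2$, fix $R$ and $L$, use $\widetilde w$ in place of $w$, and let $N\to\infty$. This is legitimate because \eqref{eq:HJ} is an algebraic identity. Let $U_2=nI(u^{(0)})$ and let $\langle\cdot\rangle$ be the expectation in the measure proportional to $e^{-2U_2}$. Integration by parts gives
\begin{equation}\label{eq:mixed}
\langle hE_U\rangle=\langle hE_{U_2}\rangle-h\langle|\nabla(U-U_2)|^2\rangle .
\end{equation}
The weight $e^{-2U_2}$ is proportional to $\exp(-\sum_p\widehat u_2(p)|\xi_p|^2)$, where $\xi_p=N^{-1/2}\sum_je^{-ipx_j}$, and only finitely many modes occur. By the Edgeworth expansion for smooth test functions \cite{GH}, the $\xi_p$ have bounded moments and are asymptotically Gaussian with variance $S(p)$. Moreover $\langle\xi_{p_1}\xi_{p_2}\xi_{p_3}\rangle=N^{-1/2}(S_1S_2S_3+o(1))$ for non-zero momenta with sum zero.

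By (a), $I$ of a kernel with $k$ variables is thus $O(h^{k/2})$. The list in the proof of Corollary \ref{cor:U} then shows that the coefficient of $h^2$ on the left of \eqref{eq:mixed} is $L^2c_2$, up to an error $\lesssim1$. On the right,
\[
hE_{U_2}=L^2\big(\tfrac12+c_1h\big)-\tfrac12h-\int|\nabla\varphi|^2d\sigma .
\]
To leading order, the expectation of the last term, including its sign, is $h^2L^2$ times
\[
\frac1{L^4}\sum p_2\cdot p_3\,\widehat u_2(p_2)\widehat u_2(p_3)S_1S_2S_3=-\frac14\int \mathsf t\,|\nabla \mathsf t|^2=\frac18\int \mathsf t^2\Delta \mathsf t .
\]
Here we used $\widehat u_2S=-\widehat{\mathsf t}/2$ and $S_1=1+\widehat{\mathsf t}(p_1)$; the term $1$ drops out by parity. In the last term of \eqref{eq:mixed} only $u^{(1)}$ contributes at order $h^2$. By Wick's rule it gives
\[
h\langle|\nabla(U-U_2)|^2\rangle=\frac{h^2}{2L^2}\sum p_1^2\Big(\frac B{2\Omega}\Big)^2S_2S_3+o(h^2).
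\]
Using $p_1^2=\omega(p_1)S_1$ and symmetrizing proves \eqref{eq:c12}.

Now let $L\to\infty$ with $R=L^{-600}$. Put $G=g*w$ and $\alpha_k=\int wG^k$, so that $|\alpha_k|\lesssim1$. For the limiting symbols, in which $\sw=1$, elementary integration in $p^2$ gives
\[
\int\Big(\widehat u_2-\frac1{2(1+p^2)}\Big)=\frac{1+\ln2}{8\pi},\qquad\int(S-1+2\widehat u_2)=\frac1{2\pi},\qquad\int p^2\widehat u_2^3=\frac3{32\pi},
\]
with the measure $dp/(2\pi)^2$. With the cut-offs present, and with $\sw/(2(1+p^2))$ as the subtracted term, these integrands are $O(\min(|p|^{-1},|p|^{-4}))$ and obey the corresponding derivative bounds. So the lattice sums differ from the integrals by $O(L^{-1/2})$, also if a factor $e^{ipx}$ with $|x|\leq R$ is inserted. The inverse Fourier transform of $1/(2(1+p^2))$ is $-\frac1{4\pi}(\ln(|x|/2)+\Gamma)+O(|x|)$. By the choice of $r_0$ we obtain
\[
u_2=G+\frac1{4\pi}+O(L^{-1/2}),\qquad \mathsf t=-2G+O(L^{-1/2})\qquad\text{on }B(0,R).
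\]
Since $p^2\widehat u_2^2=\frac12\sw\widehat u_2-p^2\widehat u_2^3$, it follows that
\[
c_1=-\frac{\alpha_1}2-\frac1{32\pi}+O(L^{-1/2}).
\]
In $c_2$ write $\Delta \mathsf t=\widetilde w-\varsigma$, where $\widehat\varsigma=\sw-p^2(1-S)$. The term $\widetilde w$ contributes $\frac12\alpha_2+o(1)$. The functions $\widehat\varsigma(p_1)(1-S_2)(1-S_3)$ and $B^2S_1S_2S_3/\Omega$ are bounded by $C\prod_i(1+p_i^2)^{-1}$, uniformly in $R$. Hence \eqref{eq:iota} is finite, and dominated convergence gives
\[
c_2=\frac{\alpha_2}2-\frac\iota{128\pi^2}+o(1).
\]
By \eqref{eq:Born}, $h_0=h-\alpha_1h^2+\alpha_2h^3+\cdots$. Up to third order, and up to errors in the coefficients that vanish as $L\to\infty$, we thus have
\[
h\Big(\frac12+c_1h+c_2h^2\Big)=\frac{h_0}2-\frac{h^2}{32\pi}-\frac{\iota h^3}{128\pi^2}.
\]
Finally, \eqref{eq:hdelta} gives $h=8\pi\delta+64\pi^2\alpha_1\delta^2+\cdots$ and $h_0=8\pi\delta+64\pi^2\alpha_1\delta^3+\cdots$. The terms with $\alpha_1$ cancel, and we are left with $4\pi(\delta-\frac12\delta^2-\iota\delta^3)$.

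\subsection{Potentials of infinite range.}
Assume \eqref{eq:tail}, and let $R_0=(a^2/\rho)^{1/4}$ and $v_0=v1_{B(0,R_0)}$. Then $\rho R_0^2$ and $\int_{|x|>R_0}v$ are $O(\delta^\infty)$, and $a_0/a=1+O(\delta^\infty)$ by \eqref{eq:cut}. So \eqref{eq:main} holds for $v_0$, and $v\geq v_0$ gives the lower bound for $v$.

The upper bound for $v_0$ was obtained in Section \ref{sec:removal} by repeating a Dirichlet ground state with $N$ particles and energy at most $N^2$. The heat kernel argument leading to \eqref{eq:marginal} below applies to this state too. Hence the repeated state has two-particle density at most $N^C$, and $v-v_0$ adds only $O(\delta^\infty)$ to its energy per unit area. The density of the repeated state is $n(1-O(L^{-1/2}))$. Starting from a slightly larger density and using monotonicity, we obtain the upper bound for $v$. This completes the proof of Theorem \ref{thm:main}. \qed

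\appendix
\section{Proofs of Lemmas \ref{lem:volume} and \ref{lem:change}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:volume}]
Choose $\zeta$ supported in a square of side $\ell+\sqrt\ell$ such that
\[
\sum_{y\in\ell\mathbb Z^2}\zeta(x-y)^2=1,\qquad\sum_{y\in\ell\mathbb Z^2}|\nabla\zeta(x-y)|^2\leq C/\ell .
\]
For (1) take $\ell=L$ and multiply the periodic ground state by $\prod_j\zeta(x_j)$. The norm is unchanged, the potential energy does not increase, and the kinetic energy increases by at most $CN/L$.

For (2), note that $e$ has a bounded Lipschitz constant on $[2n/3,5n/2]$ by convexity. So (1) and \eqref{eq:glue} give $e(n)\leq L^{-2}E_v(N)+CnL^{-1/2}$.

For the converse let $\ell=\sqrt L$ and $\ell'=\ell+\sqrt\ell+1$. Let $\cD$ be the convex envelope of $k\mapsto D(k,\ell+\sqrt\ell)$. Localize each particle of an arbitrarily large system with the translates of $\zeta$, and drop the interaction between particles assigned to different translates. Jensen's inequality gives the upper bound in
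\begin{equation}\label{eq:envelope}
\ell'^2e(x/\ell'^2)\leq\cD(x)\leq\ell^2e(x/\ell^2)+Cx/\ell ,
\end{equation}
and the lower bound follows from \eqref{eq:glue} and convexity.

The torus contains $J=\lfloor L/\ell'\rfloor^2$ mutually non-interacting squares of side $\ell+\sqrt\ell$, and $x=N/J=n\ell^2(1+O(\ell^{-1/2}))$. By \eqref{eq:envelope} and the hypothesis, $\cD$ is asymptotic to a parabola on $[x,2x]$, so it is not affine there. Thus $x$ lies in an interval $[k_1,k_2]$ with integer endpoints and $k_2\leq2x$, on which $\cD$ is affine and at whose endpoints $\cD$ equals the Dirichlet energy. Fill each square with $k_1$ or $k_2$ particles so that the total lies in $[N,N+k_2]$, and discard the surplus. This gives $E_v(N)\leq J\cD(x')$ with $x\leq x'\leq x+k_2/J$. By \eqref{eq:envelope}, $L^{-2}E_v(N)\leq e(n)+Cn\ell^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:change}]
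\emph{Step 1: one interacting pair.}
For $\kappa\geq1$ let $G_i=(-\Delta+v_i(x_1-x_2)+\kappa)^{-1}$ on $L^2(\T^N)$. We claim that
\begin{equation}\label{eq:twobody}
\|G_1-G_2\|\leq CR^{1/4}.
\end{equation}
After a Fourier transform in the centre of mass of the pair and in the other particles, we have to compare the inverses of the forms
\[
q_i(\psi)=\int2|\nabla\psi|^2+(v_i+\kappa')|\psi|^2,\qquad\kappa'\geq1,
\]
with periodic or antiperiodic conditions. If $\kappa'\geq R^{-1/4}$, there is nothing to prove.

Otherwise let $\psi$ be in the domain of $q_2$ and let $B=B(0,\sqrt R)$. Let $\psi_0$ be the mean of $\psi$ on $\partial B$, and let $\psi_\perp$ be the harmonic extension of $\psi-\psi_0$ from $\partial B$. Define $\widetilde\psi=\psi$ outside $B$ and $\widetilde\psi=\psi_0f_1+\zeta\psi_\perp$ in $B$. Here $f_1$ is the minimizer in \eqref{eq:scat} for $v_1$ on $B$, and $\zeta$ is a radial cut-off that vanishes on $B(0,R)$ and equals $1$ outside $B(0,2R)$.

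Since $\psi_\perp(0)=0$ and $|\nabla\psi_\perp|\leq CR^{-1/2}\|\nabla\psi_\perp\|_{L^2(B)}$ on $B(0,2R)$, the cut-off changes the Dirichlet integral by a factor $1+O(R)$. Radial and non-radial parts are orthogonal in both forms, and the scattering lengths agree. Hence
\[
\int_B2|\nabla\widetilde\psi|^2+v_1|\widetilde\psi|^2\leq(1+CR)\int_B2|\nabla\psi|^2+v_2|\psi|^2 .
\]
Poincar\'e's inequality gives $\|\widetilde\psi-\psi\|^2\leq CR\,q_2(\psi)$, and therefore $q_1(\widetilde\psi)\leq(1+CR^{3/8})q_2(\psi)$. Apply this to $\psi=G_2\phi$, for which $q_2(\psi)\leq\|\phi\|^2$. Then
\[
\langle\phi,G_1\phi\rangle\geq2\,{\rm Re}\langle\phi,\widetilde\psi\rangle-q_1(\widetilde\psi)\geq\langle\phi,G_2\phi\rangle-CR^{3/8}\|\phi\|^2 .
\]
Exchanging the two potentials proves \eqref{eq:twobody}.

\emph{Step 2: all pairs.}
Let $H_i$ be the $N$-body Hamiltonian for $v_i$, with ground state energy $E_i$, and let $\Psi\geq0$ be a normalized ground state of $H_2$. By the Feynman--Kac formula, $\Psi\leq e^{tE_2}e^{t\Delta}\Psi$. Taking $t=N^{-2}$ and using the Cauchy--Schwarz inequality in the first $k\leq4$ variables, we get
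\begin{equation}\label{eq:marginal}
\int\Psi^2\,dx_{k+1}\cdots dx_N\leq CN^{2k}.
\end{equation}
Let $s=R^{1/12}$. Let $X_t$ be the Brownian motion generated by $\Delta$, and let $T$ be an independent exponential time with mean $s$. Then
\[
\langle\Psi,(1+sH_i)^{-1}\Psi\rangle=\int\E_X\Big[\Psi(X_0)\Psi(X_T)\prod_e(1-y_e^i)\Big]dX,
\]
where $e$ runs over pairs and $1-y^i_e$ is the Feynman--Kac weight of the pair $e$. We have $0\leq y_e^i\leq1_{\mathcal C_e}$, where $\mathcal C_e$ is the event that this pair comes within distance $R$ before time $T$. So replacing the product by $1-\sum_ey_e^i$ causes an error of at most $\sum_{e\neq e'}1_{\mathcal C_e\cap\mathcal C_{e'}}$.

By $2\Psi(X_0)\Psi(X_T)\leq\Psi(X_0)^2+\Psi(X_T)^2$ and time reversal, each term of this sum contributes at most
\[
\int\Psi(X)^2\,\mathbb P_X(\mathcal C_e\cap\mathcal C_{e'})\,dX\leq CN^8L^4(R^2+s)^2\leq CN^{10}s^2 .
\]
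Indeed, given the Brownian increments, the two independent relative coordinates must start within distance $R$ plus their maximal displacements from the origin, and we can use \eqref{eq:marginal}.

For each $e$, the contributions of $y_e^1$ and $y_e^2$ differ by at most $s^{-1}\|G_1-G_2\|\leq Cs^2$, by \eqref{eq:twobody} with $\kappa=1/s$. Summing over all pairs, and over all pairs of pairs, gives
\[
\frac1{1+sE_1}\geq\langle\Psi,(1+sH_1)^{-1}\Psi\rangle\geq\frac1{1+sE_2}-CN^{14}s^2 .
\]
Since $sE_2\leq1$ and $N^{14}s$ is small, this implies $E_1\leq E_2+CN^{14}s$.
\end{proof}

\end{document}
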